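\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\begin{abstract}
Let $R$ be a ring of $S$-integers in a number field, with infinitely many units. If no prime of $R$ has norm $3$, then every sum of cubes in $R$ is a sum of four cubes, in infinitely many ways. If $R$ has primes of norm $3$ and they are unramified, the same holds for every sum of cubes which is not congruent to $\pm4$ modulo the square of any of them.
\end{abstract}

\title{Sums of Four Cubes in Number Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $F$ be a number field, $S$ a finite set of places containing the archimedean ones, and $R$ the ring of $S$-integers. By a \emph{prime} we mean a maximal ideal $\fp$ of $R$. We write $N\fp=|R/\fp|$ for its norm, $v_\fp$ for its valuation, and $R_\fp\subset F_\fp$ for the completions. The sums of cubes form a subring of $R$, and the \emph{four cubes problem} for $R$ asks whether
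\begin{equation}
\label{four}
x_1^3+x_2^3+x_3^3+x_4^3=n
\end{equation}
has a solution in $R^4$ for every $n$ in this subring. Some bounded number of cubes always suffices (see Stemmler \cite{St}), since the identity
$$6t=(t+1)^3+(t-1)^3+(-t)^3+(-t)^3$$
reduces that question to one about $R/6R$. However, this identity already uses four cubes.

For $R=\Z$ the problem is a well-known open one. Dem'yanenko \cite{De} solved (\ref{four}) for all $n\not\equiv\pm4\pmod 9$, and Cohn \cite{Co} proved that every Gaussian integer is a sum of four cubes. Both proofs cover residue classes by explicit polynomial identities suited to the ring in question. For a general number field, Davidson \cite{Da} has recently shown that almost all totally positive integers which are locally sums of four cubes are so globally. He also shows that there are completions above $3$, such as $\Q_3(\sqrt{-3})$, where five cubes are needed. Some hypothesis at $3$ is therefore unavoidable.

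In this note we solve the four cubes problem for every $R$ which has infinitely many units and no prime of norm $3$. In particular, together with Cohn's theorem, this settles it for the ring of integers of every number field containing $\sqrt{-1}$, $\sqrt2$, or $\sqrt5$. When there are unramified primes of norm $3$, we obtain the analogue of Dem'yanenko's theorem. The precise statement is Theorem~\ref{main}. We do not settle the problem for $\Z$.

Following Mordell \cite{M1}, we group the cubes in pairs. We then turn (\ref{four}) into three simultaneous divisibility conditions, like the two which occur in his study of $xyz=G(x,y)$ \cite{M2} (see also Koll\'ar and Li \cite{KL}). Choosing the unknowns one at a time by Dirichlet's theorem leaves a single congruence, modulo the last prime chosen. In their work on division chains, Cooke and Weinberger \cite{CW} solved such a congruence by making a unit a primitive root, which required the Generalized Riemann Hypothesis. Our argument is unconditional. The last congruence has three terms, so large subgroups of the residue field are enough. We generate these by auxiliary primes, using a lemma of Matthews \cite{Ma} and Gupta and Murty \cite{GM}, and use a unit only to correct the congruences at the auxiliary primes.

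We fix a non-zero $n\in R$. For non-zero $a,b,c$ in a field containing $F$, we set
$$c'=\frac{4n-a^6+b^6}{3c}$$
and
$$\Phi(a,b,c)=\Bigl(\frac{a^2}2+\frac{c'+c}{4a},\ \frac{a^2}2-\frac{c'+c}{4a},\ -\frac{b^2}2+\frac{c'-c}{4b},\ -\frac{b^2}2-\frac{c'-c}{4b}\Bigr).$$
Let $\Omega_\fp$ denote the set of $(a,b,c)\in(F_\fp^\times)^3$ such that $\Phi(a,b,c)\in R_\fp^4$. This set is open, and $a,b\in R_\fp$ for each of its elements.

\begin{lem}
\label{formula}
The map $\Phi$ has the following properties.
\begin{enumerate}
\item Every value of $\Phi$ is a solution of (\ref{four}).
\item Suppose (\ref{four}) has a solution in $R_\fp^4$ such that $x_1+x_2$ and $-(x_3+x_4)$ are non-zero squares, and $x_1\ne x_2$ or $x_3\ne x_4$. Then $\Omega_\fp$ is non-empty.
\item Suppose $\fp\nmid 6$, and $a,b,c$ are non-zero elements of $R_\fp$, at least two of which are units. Then $(a,b,c)\in\Omega_\fp$ provided that
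$$a\mid 4n+b^6+3c^2,\qquad b\mid 4n-a^6-3c^2,\qquad c\mid 4n-a^6+b^6.$$
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $x_1+x_2=a^2$ and $x_3+x_4=-b^2$, and let $u=a(x_1-x_2)$ and $v=b(x_3-x_4)$. From $4(x^3+y^3)=(x+y)^3+3(x+y)(x-y)^2$ we get
$$4(x_1^3+x_2^3+x_3^3+x_4^3)=a^6-b^6+3(u-v)(u+v).$$
For the point $\Phi(a,b,c)$ we have $u-v=c$ and $u+v=c'$, which gives (1). In (2), $u$ and $v$ are not both zero, so after interchanging $x_3$ and $x_4$ if necessary, we have $u\neq v$. The solution is then $\Phi(a,b,u-v)$. In (3), the last condition says that $c'\in R_\fp$, which is enough if $a$ and $b$ are units. Otherwise $c$ is a unit, and the formulas
$$3c(c'\pm c)=4n-a^6+b^6\pm3c^2$$
show that $a\mid c'+c$ and $b\mid c'-c$.
\end{proof}

We call $n$ \emph{admissible} if it is a cube modulo $3R$ and a sum of cubes modulo each prime dividing $2$. Since cubing is additive modulo $3$, every sum of cubes is admissible.

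\begin{prop}
\label{local}
If $n$ is admissible, then $\Omega_\fp$ is non-empty in each of the following cases:
\begin{enumerate}
\item $N\fp\ne3$;
\item $N\fp=3$ and $n\in\fp$;
\item $F_\fp=\Q_3$ and $n\not\equiv\pm4\pmod{\fp^2}$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\fp\nmid6$, then $(1,1,1)\in\Omega_\fp$.

Suppose $\fp\mid2$, and let $k=R/\fp$. The non-zero sums of $j$ cubes in $k$ form a union of cosets of $(k^\times)^3$. These sets increase strictly with $j$ until they stabilize, and there are at most three cosets. Hence the residue $\bar n$ is a sum of three cubes. We can therefore write $\bar n=\sum_{i=1}^4\bar x_i^3$ with $\bar x_1\ne0$ and $\bar x_2=0$, using $(1,0,1,0)$ if $\bar n=0$. Every element of $k$ is a square, so there are a unit $a$ and a non-zero $b$ in $R_\fp$ such that $a^2$ reduces to $\bar x_1$ and $-b^2$ reduces to $\bar x_3+\bar x_4$. Lift $\bar x_3$ to $x_3\in R_\fp$, and let $x_4=-b^2-x_3$. The polynomial
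$$t^3+(a^2-t)^3+x_3^3+x_4^3-n$$
has the root $\bar x_1$ in $k$, and its derivative $3a^2(2t-a^2)$ takes unit values. By Hensel's lemma it has a root $x_1\in R_\fp$. Setting $x_2=a^2-x_1$, we see that $x_1-x_2$ is a unit, and part (2) of Lemma~\ref{formula} applies.

Suppose $\fp\mid3$, and write $n\equiv s^3\pmod{3R}$. In cases (1) and (2) there is a unit $t\in R_\fp$ with $t^2\not\equiv\pm s\pmod\fp$. Indeed, in the first case the residue field has at least four non-zero squares, and in the second $s\in\fp$. Then $a=(t+s/t)/2$ and $b=(t-s/t)/2$ are units, and
$$a^6-b^6\equiv(a^2-b^2)^3=s^3\equiv4n\pmod{3R_\fp}.$$
Thus $(a,b,1)\in\Omega_\fp$.

It remains to treat case (3) when $n$ is a unit. The substitution
$$(x_1,x_2,x_3,x_4)\mapsto(-x_3,-x_4,-x_1,-x_2)$$
changes the sign of $n$ and preserves the conditions in part (2) of Lemma~\ref{formula}. We may therefore assume that $n$ is $1$ or $7$ modulo $9$. Every element of $1+9\Z_3$ is a sixth power. If $n\equiv1$, we write $n+729=a^6$ and use the solution $(a^2,0,-9,0)$. If $n\equiv7$, we write $4(n+729)=a^6$ and use $(a^2/2,a^2/2,-9,0)$.
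\end{proof}

To pass from local solutions to global ones we need three known facts, whose short proofs we include. The first is the classical estimate by Jacobi sums.

\begin{lem}
\label{jacobi}
Let $k$ be a field with $q\ge5$ elements, and let $G_1,G_2$ be subgroups of $k^\times$ whose indices satisfy $d_1d_2\le\sqrt q$. For all $A,B,C\in k^\times$, there exist $g_1\in G_1$ and $g_2\in G_2$ with $Ag_1+Bg_2=C$.
\end{lem}

\begin{proof}
We may assume $C=1$. The number of solutions, multiplied by $d_1d_2$, is
$$\sum_{\chi_1,\chi_2}\overline{\chi_1(A)\chi_2(B)}\sum_{t\ne0,1}\chi_1(t)\chi_2(1-t),$$
where $\chi_i$ ranges over the characters of $k^\times/G_i$. The inner sum is $q-2$ if both characters are trivial, and otherwise has absolute value at most $\sqrt q$. The total is thus at least $q-2-(\sqrt q-1)\sqrt q=\sqrt q-2>0$.
\end{proof}

Densities of sets of primes are natural densities, the primes being ordered by norm. The next lemma is the one taken from \cite{Ma} and \cite{GM}.

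\begin{lem}
\label{large}
Let $\gamma_1,\ldots,\gamma_4\in F^\times$ be multiplicatively independent. For all primes $\fq$ outside a set of density zero, they generate a subgroup of $(R/\fq)^\times$ of index at most $(N\fq)^{1/4}$.
\end{lem}

\begin{proof}
We discard the finitely many primes at which some $\gamma_i$ is not a unit. If $N\fq\le X$ and the index exceeds $(N\fq)^{1/4}$, then the subgroup has fewer than $X^{3/4}$ elements. Let $E=\lfloor X^{3/16}\rfloor$. As $(E+1)^4>X^{3/4}$, there is a non-zero $(e_1,\ldots,e_4)\in\Z^4$ with $|e_i|\le E$ and
$$v_\fq(\gamma_1^{e_1}\cdots\gamma_4^{e_4}-1)>0.$$
There are $O(E^4)$ numbers $\gamma_1^{e_1}\cdots\gamma_4^{e_4}-1$ to consider. Each is non-zero of logarithmic height $O(E)$, so it has positive valuation at $O(E)$ primes. The number of exceptional $\fq$ is therefore $O(X^{15/16})$.
\end{proof}

\begin{lem}
\label{dirichlet}
Let $\Sigma$ be a finite set of primes, and for $\fp\in\Sigma$ let $W_\fp\subset F_\fp^\times$ be non-empty and open. There is a set of primes $\fq\notin\Sigma$, of positive density, for each of which some $c\in F^\times$ satisfies
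$$c\in W_\fp\ \ (\fp\in\Sigma),\qquad v_\fq(c)=1,\qquad v_\fp(c)=0\ \ (\fp\notin\Sigma\cup\{\fq\}).$$
If $\kappa\in F^\times$ has odd valuation at some prime outside $\Sigma$, we may require in addition that $\kappa$ be a non-zero square modulo $\fq$.
\end{lem}

\begin{proof}
By weak approximation, some $c_1\in F^\times$ lies in every $W_\fp$. Choose a modulus $\mathfrak f$ supported on $\Sigma$ such that $\lambda c_1$ lies in every $W_\fp$ whenever $\lambda\equiv1\pmod{\mathfrak f}$ in the multiplicative sense. Let $\mathfrak c$ be the part prime to $\Sigma$ of the fractional ideal $c_1\mathcal O_F$. If $\fq\cap\mathcal O_F$ belongs to the ray class of $\mathfrak c$, it equals $\lambda\mathfrak c$ for such a $\lambda$, and we take $c=\lambda c_1$. These primes have positive density. The ray class field is unramified outside $\Sigma$, so it does not contain $\sqrt\kappa$, and the last assertion follows from Chebotarev's theorem.
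\end{proof}

By a \emph{system of local conditions} we mean a family of non-empty open sets $V_\fp\subset\Omega_\fp$, one for each prime, with $V_\fp=\Omega_\fp$ for all but finitely many $\fp$. We first make two of the three coordinates global.

\begin{prop}
\label{pair}
For every system of local conditions, there exist non-zero $a_0,b_0\in R$, with $4n-a_0^6\ne0$ and $4n+b_0^6\ne0$, such that every $V_\fp$ contains a point of the form $(a_0,b_0,c_\fp)$.
\end{prop}

\begin{proof}
Let $\Sigma$ be a non-empty finite set containing the primes which divide $6n$, those of norm less than $144$, and those for which $V_\fp\ne\Omega_\fp$. For $\fp\in\Sigma$, choose a non-empty open box $A_\fp\times B_\fp\times C_\fp\subset V_\fp$ such that $B_\fp$ contains no root of $t^6+4n$. Note that $A_\fp,B_\fp\subset R_\fp$.

Choose a prime $\fl\notin\Sigma$ such that $4n=\theta^6$ for some $\theta\in R_\fl$. By the Chinese remainder theorem, there is an $a_0\in R$ which lies in every $A_\fp$ and satisfies $v_\fl(a_0-\theta)=1$. As $\fl\nmid6n$, the element $\kappa=3(4n-a_0^6)$ has valuation $1$ at $\fl$.

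Let $\Sigma'$ be the set of primes outside $\Sigma$ which divide $a_0$. It does not contain $\fl$. For $\fp\in\Sigma'$, Lemma~\ref{jacobi}, applied to the sixth powers and the squares, gives a solution of $b^6+3c^2=-4n$ in $(R/\fp)^\times$. Let $B_\fp\subset R_\fp^\times$ be the residue class of this $b$. By Hensel's lemma, for each $b\in B_\fp$ there is a unit $c$ with $4n+b^6+3c^2=0$. Then $(a_0,b,c)\in\Omega_\fp=V_\fp$ by part (3) of Lemma~\ref{formula}.

We now apply Lemma~\ref{dirichlet} to $\Sigma\cup\Sigma'$, the sets $B_\fp$, and $\kappa$, obtaining an element $b_0\in R$ and a prime $\fq$. The required $c_\fp$ exists for $\fp\in\Sigma\cup\Sigma'$ by construction. At $\fq$, Hensel's lemma gives a unit $c_\fq$ with $3c_\fq^2=4n-a_0^6$, and part (3) of Lemma~\ref{formula} applies again. At every other prime $a_0$ and $b_0$ are units, and we take $c_\fp=1$.
\end{proof}

From now on we assume that $R^\times$ is infinite.

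\begin{prop}
\label{triple}
For every system of local conditions, some $(a,b,c)\in(F^\times)^3$ belongs to every $V_\fp$.
\end{prop}

\begin{proof}
Take $a_0,b_0$ as in Proposition~\ref{pair}, and let
$$A=4n+b_0^6,\qquad B=4n-a_0^6.$$
Let $\Sigma$ consist of the primes which divide $6na_0b_0$ and those for which $V_\fp\ne\Omega_\fp$. As the $V_\fp$ are open, we can choose a non-zero ideal $\fm$, whose prime divisors are the elements of $\Sigma$, and non-empty open sets $W_\fp\subset F_\fp^\times$ for $\fp\in\Sigma$, such that
\begin{equation}
\label{stable}
(\lambda a_0,\mu b_0,c)\in V_\fp\quad\text{whenever}\quad\fp\in\Sigma,\ \ \lambda,\mu\in1+\fm,\ \ c\in W_\fp.
\end{equation}

We begin by choosing the auxiliary primes. Let $p_1,\ldots,p_8\ge5$ be distinct rational primes which split completely in $F(\sqrt{-3A},\sqrt{3B})$ and lie below no place of $S$, no prime of $\Sigma$, and no prime dividing $AB$. For each $i$, fix a prime $\fp_i$ above $p_i$, so that $R_{\fp_i}=\Z_{p_i}$. Let $\eta\in R^\times$ have infinite order and be congruent to $1$ modulo $\fm\fp_1\cdots\fp_8$. For $j\ge0$ we set
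$$\Lambda_i(j)=1+(\eta-1)p_i^j\Z_{p_i}.$$
This is a pro-$p_i$ group, so raising to the sixth power is an automorphism of it. For every positive integer $k$, the element $\eta^k$ topologically generates $\Lambda_i(v_{p_i}(k))$. Since the $p_i$ are distinct, it follows that
\begin{equation}
\label{dense}
\text{the powers of $\eta^k$ are dense in }\ \prod_{i=1}^8\Lambda_i(v_{p_i}(k)).
\end{equation}

Next we choose $c$. Define
$$W_{\fp_i}=\begin{cases}
\{c\in\Z_{p_i}^\times\mid-4n-3c^2\in b_0^6\Lambda_i(0)\}&\text{if }i\le4,\\
\{c\in\Z_{p_i}^\times\mid4n-3c^2\in a_0^6\Lambda_i(0)\}&\text{if }i\ge5.
\end{cases}$$
These sets are open, and they contain $\sqrt{-A/3}$ and $\sqrt{B/3}$ respectively. Let $\mathcal Q$ be the set of primes of positive density given by Lemma~\ref{dirichlet} for $\Sigma\cup\{\fp_1,\ldots,\fp_8\}$ and the sets $W_\fp$.

A prime $\fq$ with $p_i^{j+1}\mid N\fq-1$ splits completely in $F(\zeta_{p_i^{j+1}})$, and the density of such primes tends to $0$ as $j\to\infty$. We can therefore fix $j$ such that
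$$\mathcal Q'=\{\fq\in\mathcal Q\mid v_{p_i}(N\fq-1)\le j\text{ for }1\le i\le8\}$$
has positive lower density. For $1\le l\le8$, let $\pi_l\in R$ generate a positive power of $\fp_l$. Replacing $\pi_l$ by a power, we may assume that
\begin{equation}
\label{aux}
\pi_l\in1+\fm,\qquad\pi_l\in\Lambda_i(j)\ \text{ for all }i\ne l.
\end{equation}
The $\pi_l$ are multiplicatively independent. By Lemma~\ref{large}, there exists $\fq\in\mathcal Q'$, of norm $q$ say, such that the images in $(R/\fq)^\times$ of
$$\langle\pi_1^6,\ldots,\pi_4^6\rangle\quad\text{and}\quad\langle\pi_5^6,\ldots,\pi_8^6\rangle$$
both have index at most $q^{1/4}$. We fix this $\fq$ and the corresponding element $c$ of Lemma~\ref{dirichlet}. As $c\in W_{\fp_i}$, there exist $\beta_i\in b_0\Lambda_i(0)$ for $i\le4$ and $\alpha_i\in a_0\Lambda_i(0)$ for $i\ge5$ such that
$$\beta_i^6=-4n-3c^2,\qquad\alpha_i^6=4n-3c^2.$$

We look for $a$ and $b$ in the form
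$$a=a_0\eta^r\pi_1^{e_1}\cdots\pi_4^{e_4},\qquad b=b_0\eta^s\pi_5^{e_5}\cdots\pi_8^{e_8},$$
with $r,s\in\Z$ and $e_l\ge0$, and we choose the exponents in three steps.

First, by (\ref{dense}) with $k=1$, we can choose $r$ and $s$ so that
\begin{equation}
\label{close}
b\in\beta_i\Lambda_i(j)\ \ (i\le4),\qquad a\in\alpha_i\Lambda_i(j)\ \ (i\ge5)
\end{equation}
when all the $e_l$ are zero. By (\ref{aux}), these conditions then hold for all values of the $e_l$.

Second, $\fq$ does not divide $6na_0b_0$, so by Lemma~\ref{jacobi} we can choose $e_1,\ldots,e_8\ge0$ such that
\begin{equation}
\label{last}
a^6-b^6\equiv4n\pmod\fq.
\end{equation}

Third, we add multiples of $q-1$ to $r$ and $s$. This preserves (\ref{last}) and does not change the valuation of $a$ or $b$ at any prime. Since $\fq\in\mathcal Q'$, (\ref{dense}) shows that the closure of the powers of $\eta^{q-1}$ contains $\prod_i\Lambda_i(j)$. In view of (\ref{close}), we can thus bring $b$ arbitrarily close to $\beta_i$ for all $i\le4$, and $a$ arbitrarily close to $\alpha_i$ for all $i\ge5$. In particular, we can arrange that
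$$v_{\fp_i}(b-\beta_i)\ge v_{\fp_i}(a)\ \ (i\le4),\qquad v_{\fp_i}(a-\alpha_i)\ge v_{\fp_i}(b)\ \ (i\ge5).$$

We claim that $(a,b,c)$ now lies in every $V_\fp$. For $\fp\in\Sigma$ this follows from (\ref{stable}). For the other primes $V_\fp=\Omega_\fp$, and we use part (3) of Lemma~\ref{formula}. At $\fp_i$ with $i\le4$, the elements $b$ and $c$ are units, and $a$ divides
$$b^6-\beta_i^6=4n+b^6+3c^2.$$
At $\fp_i$ with $i\ge5$, the elements $a$ and $c$ are units, and $b$ divides
$$\alpha_i^6-a^6=4n-a^6-3c^2.$$
At $\fq$, the elements $a$ and $b$ are units and $v_\fq(c)=1$, so (\ref{last}) is the required divisibility. At each remaining prime, $a$, $b$, and $c$ are all units. This proves the claim.
\end{proof}

\begin{thm}
\label{main}
Let $R$ be a ring of $S$-integers with infinitely many units, and let $n\in R$ be a non-zero sum of cubes or, more generally, a non-zero admissible element. Suppose that for each prime $\fp$ of norm $3$, either $n\in\fp$, or $\fp$ is unramified over $\Q$ and $n\not\equiv\pm4\pmod{\fp^2}$. Then $n$ is a sum of four cubes in $R$, and its representations are Zariski dense in the hypersurface (\ref{four}).

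In particular, if $R$ has no prime of norm $3$, then every sum of cubes in $R$ is a sum of four cubes in infinitely many ways.
\end{thm}

\begin{proof}
By Proposition~\ref{local}, the sets $\Omega_\fp$ form a system of local conditions. By Proposition~\ref{triple}, the set $T$ of triples in $(F^\times)^3$ which lie in every $\Omega_\fp$ is non-empty. By part (1) of Lemma~\ref{formula}, $\Phi(T)$ consists of solutions of (\ref{four}) in $R^4$.

We may also replace one $\Omega_\fp$ by an arbitrary non-empty open subset of it. Hence $T$ is dense in $\Omega_\fp$, and so it is Zariski dense in $\mathbb G_m^3$. The map $\Phi$ has finite fibers, since a value determines $a^2$ and $b^2$, and $c=a(x_1-x_2)-b(x_3-x_4)$. As the hypersurface (\ref{four}) is irreducible of dimension $3$, the set $\Phi(T)$ is Zariski dense in it. The last assertion follows, the case $n=0$ being obvious.
\end{proof}

\begin{rmk}
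If $3$ is unramified in $R$ and there is no prime of norm $4$, then every element of $R$ is admissible. Indeed, $R/3R$ is a product of finite fields of characteristic $3$. Moreover, in a field of order $q>4$ the sums of cubes form a subfield with at least $(q+2)/3>\sqrt q$ elements, which must be the whole field. Thus, for example, every element of $\Z[\sqrt2]$, and every element of $\Z[\zeta_p]$ for a prime $p\ge5$, is a sum of four cubes.
\end{rmk}

\begin{rmk}
Theorem~\ref{main} does not apply to $\Z$ or to the rings of integers of imaginary quadratic fields, since Proposition~\ref{triple} uses a unit of infinite order. The classes $\pm4$ are excluded for a different reason. If $F_\fp=\Q_3$ and $n\equiv\pm4\pmod{\fp^2}$, then in every solution of (\ref{four}) over $\Z_3$ the four $x_i$ are units congruent to one another modulo $3$. Hence $-(x_1+x_2)(x_3+x_4)$ is not a square, and $\Omega_\fp$ is empty. These classes cannot be reached through $\Phi$, however many units $R$ has, and we leave them open.
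\end{rmk}

\end{document}
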